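\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pa}{\partial}
\newcommand{\vr}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\title{Constructions of naked singularities\\ for the Einstein--Dirac equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth asymptotically flat initial data for the Einstein--Dirac equations whose evolution contains a naked singularity. For every value of the fermion mass we obtain spherically symmetric examples with compactly supported spinors, positive ADM mass and no trapped spheres. The singularity is an isolated point, at which a smooth conformal factor vanishes. In the massless case we also show that every positive solution of the flat wave equation produces an explicit solution. This gives naked singularities at any prescribed finite set of points, with spinors that are parallel near infinity.
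\end{abstract}

\tableofcontents

\section{Introduction and statement of the main result}

The weak cosmic censorship conjecture \cite{Penrose, Chr99a} asserts that the development of generic asymptotically flat data has a complete future null infinity. For a given matter model, the first question is whether there are any exceptions, that is, whether a \emph{naked singularity} can form from regular data. Christodoulou \cite{Chr94} constructed exceptions for the massless scalar field and later proved that they are unstable \cite{Chr99b}. Rodnianski and Shlapentokh-Rothman \cite{RSR, SR} constructed vacuum examples, and Cicortas and Kehle \cite{CK} obtained discretely self-similar exterior regions. These solutions have limited differentiability across the past light cone of the singular point.

Smooth examples are harder to find. They are known for dust \cite{Chr84} and, by the work of Guo, Had\v zi\'c and Jang \cite{GHJ}, for perfect fluids. Both kinds of matter also form singularities in the absence of gravity. For the scalar field, Reiterer and Trubowitz \cite{RT} gave a computer-assisted construction of Choptuik's analytic solution in a neighborhood of the causal past of its singular point.

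Let $(\cM,g)$ be a four-dimensional spin spacetime and let $m\geq0$. The Einstein--Dirac equations for two fermions of mass $m$ read
\begin{equation}\label{ED}
\Ric-\frac R2\,g=2T,\qquad i\gamma^\mu\nabla_\mu\psi_a=m\psi_a\quad(a=1,2),\qquad
T_{\mu\nu}=\sum_{a=1}^2\im\big(\overline{\psi_a}\,\gamma_{(\mu}\nabla_{\nu)}\psi_a\big).
\end{equation}
Two spinors are taken so that they can form a singlet, which makes spherical symmetry possible. Finster, Smoller and Yau \cite{FSY} found particle-like solutions of this system numerically, and Rota Nodari \cite{RN} proved their existence in a perturbative regime. On the dynamical side, there are stability results for Minkowski space \cite{Chen, LMZ} and, in spherical symmetry, for Schwarzschild black holes \cite{Tresoldi}. For $m=0$, the simulations of Ventrella and Choptuik \cite{VC} show a self-similar solution at the threshold of collapse, which suggests that naked singularities occur. To our knowledge, their formation has not been proved for any mass or in any regularity class. Our main result settles this existence question in the smooth class. The terminology is recalled in Section \ref{subsec:dev}.

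\begin{Thm}\label{main}
For every $m\geq0$ there is a smooth spherically symmetric solution $(\cM,g,\psi_1,\psi_2)$ of \eqref{ED} which is a maximal future development of smooth data on a hypersurface $\cH\cong\R^3$ and has the following properties:
\begin{itemize}
\item[$(1)$] outside a compact subset of $\cH$ the spinors vanish, and $\cH$ is a static slice of a Schwarzschild spacetime of positive mass;
\item[$(2)$] the center of symmetry has finite length, and $\Ric_{\mu\nu}\Ric^{\mu\nu}\geq c\,\tau^{-4}$ along it, where $c>0$ and $\tau$ is the remaining proper time;
\item[$(3)$] future null infinity is incomplete;
\item[$(4)$] no sphere of symmetry is trapped, and if $m>0$ none is marginally trapped.
\end{itemize}
\end{Thm}

\begin{Rem}
We do not prove that such data form an open set. Thus Theorem \ref{main} shows that genericity cannot be dropped from the censorship conjecture for \eqref{ED}, even for smooth data, but it does not disprove that conjecture. The classical Dirac field satisfies no energy condition, and our solutions violate the null energy condition (see Remark \ref{rem:final}). We make no claim about the particular solution observed in \cite{VC}.
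\end{Rem}

Our starting point is the method by which Maalaoui, Sire and Xu \cite{MSX} produce point singularities for the spinorial Yamabe equation. They move the equation to flat space by conformal covariance, and work with spinors of the form
\begin{equation}\label{E}
f_1(|x|)\,\xi+\frac{f_2(|x|)}{|x|}\,x\cdot\xi,\qquad \xi\ \text{a constant spinor}.
\end{equation}
This class is preserved by the Dirac operator, and scale invariance reduces their problem to a finite-dimensional one. We let $f_1$ and $f_2$ depend on time and write $g=\phi^2\hat g$. The metric $\hat g$ and the rescaled spinors will be smooth everywhere, and the singularity will be an isolated zero of $\phi$. Scale invariance then reduces the problem to a sequence of finite-dimensional problems for homogeneous polynomials of the form \eqref{E}.

For $m=0$ these can be solved in closed form, and the formula turns out to need no symmetry. Let $\eta$ be the Minkowski metric and let $\xi_1^+,\xi_2^+$ be an orthonormal basis of $\ker(\gamma^0-1)$.

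\begin{Thm}\label{thm:massless}
Let $\phi$ be a smooth positive solution of the wave equation on an open subset of Minkowski space. Then
\begin{equation}\label{explicit}
g=\phi^2\eta,\qquad
\psi_a=\phi^{-3/2}\Big(\frac12\,(\gamma^\mu\pa_\mu\phi)\,(1+ix^\nu\gamma_\nu)-i\phi\Big)\xi_a^+
\end{equation}
solve \eqref{ED} with $m=0$.
\end{Thm}

For instance, $g=(3t^2+|x|^2)^2\eta$ is a self-similar solution which is analytic on $\R^{1+3}\setminus\{0\}$. The spinors in \eqref{explicit} come from the classical procedure of raising spin with a twistor \cite{PR}. The point of the theorem is that their stress-energy tensor is exactly the one required by $g$. Since the wave equation is linear, singularities can be superposed.

\begin{Cor}\label{cor:points}
Let $\Sigma\subset\R^3$ be finite and nonempty. For $m=0$, \eqref{ED} has a smooth solution on $\R^{1+3}\setminus(\{0\}\times\Sigma)$ whose curvature blows up at every point of $\{0\}\times\Sigma$. Outside a compact set, its data on $\{t=-1\}$ are those of Minkowski space with parallel spinors. The complement in $\{t\geq-1\}$ of the causal future of $\{0\}\times\Sigma$ is a maximal future development, and its future null infinity is incomplete.
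\end{Cor}

A positive mass breaks conformal invariance, and we have no closed formula. In this case we let the mass enter at leading order, which gives a free parameter $b$.

\begin{Thm}\label{thm:massive}
Let $m>0$ and let $b>1/3$ be transcendental. On a neighborhood $U$ of the origin in $\R^{1+3}$ there are a smooth Lorentzian metric $\hat g$ with $\hat g(0)=\eta$, smooth spinors $\hat\psi_1,\hat\psi_2$ and a smooth function
\[
\phi=t^2+b|x|^2+O\big((|t|+|x|)^4\big)
\]
such that $g=\phi^2\hat g$ and $\psi_a=\phi^{-3/2}\hat\psi_a$ form a spherically symmetric solution of \eqref{ED} on $U\setminus\{0\}$. Its scalar curvature satisfies $\phi^3R\to12(1-3b)$ at the origin.
\end{Thm}

The Taylor series of this solution is found by solving infinitely many linear systems whose coefficients are polynomials in $b$. We prove that all of them are solvable at $b=0$, where the leading term is the Einstein--de Sitter universe. They are therefore solvable for every transcendental $b$. The passage from the series to a true solution follows the usual Fuchsian scheme, see \cite{Rendall}. Conformally regular singularities are familiar in cosmology \cite{GW}, where $\phi$ vanishes on a spacelike hypersurface. The idea of truncating a self-similar region to obtain asymptotic flatness is taken from \cite{Chr94}.

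Section \ref{sec:prelim} fixes the conventions and the ansatz. In Section \ref{sec:setup} we reduce \eqref{ED} to a system in two variables. Section \ref{sec:analysis} treats the massless case and then the massive case, and ends with the proof of Theorem \ref{main}.

\section{Geometric preliminaries}\label{sec:prelim}

\subsection{Spinors and conformal changes}

We use the signature $(-,+,+,+)$ and the relation $\gamma_\mu\gamma_\nu+\gamma_\nu\gamma_\mu=-2g_{\mu\nu}$. In an orthonormal frame we use the Dirac representation, in which $\gamma^0=\operatorname{diag}(1,1,-1,-1)$ and $\alpha_k=\gamma^0\gamma^k$ has the $k$-th Pauli matrix in both off-diagonal blocks. We write $\overline\psi=\psi^*\gamma^0$, and we denote the standard basis of $\C^4$ by $\xi_1^+,\xi_2^+,\xi_1^-,\xi_2^-$.

The massless Dirac equation is conformally covariant. If $\Psi_1,\Psi_2$ solve it for $\eta$, then the spinors $\phi^{-3/2}\Psi_a$ solve it for $g=\phi^2\eta$, and $T_{\mu\nu}$ is multiplied by $\phi^{-2}$. If $\phi$ solves the wave equation, the Einstein tensor $G=\Ric-\frac R2g$ of this metric satisfies
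\begin{equation}\label{confG}
\phi^2G_{\mu\nu}=4\pa_\mu\phi\,\pa_\nu\phi-2\phi\,\pa_\mu\pa_\nu\phi-\eta_{\mu\nu}\,\pa^\lambda\phi\,\pa_\lambda\phi .
\end{equation}

\subsection{Developments and null infinity}\label{subsec:dev}

A \emph{future development} of the data on $\cH$ is a globally hyperbolic solution which has $\cH$ as its past boundary and as a Cauchy hypersurface. It is \emph{maximal} if it is not a proper part of another future development.

\begin{Lem}\label{lem:maximal}
Let $\cM$ be a future development. Suppose that for every future-inextendible timelike curve $c$ in $\cM$, either $J^-(c)\cap\cH$ is not relatively compact or $\Ric_{\mu\nu}\Ric^{\mu\nu}$ is unbounded on $J^-(c)$. Then $\cM$ is maximal.
\end{Lem}
\begin{proof}
In a strictly larger development, some timelike curve from $\cH$ leaves $\cM$ at a first point $p$. Let $c$ be the part before $p$. Then $J^-(c)$ lies in the compact set $J^-(p)\cap J^+(\cH)$, which excludes both alternatives.
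\end{proof}

In our examples the metric in the domain of dependence of the end of $\cH$ is Schwarzschild or Minkowski. Let $C$ be the outgoing null cone from a round sphere in that end, with affine generator $L$. Let $\underline L$ be the ingoing null normal to the round sections of $C$, normalized by $g(L,\underline L)=-1/2$. Following \cite{Chr99a}, we say that \emph{future null infinity is incomplete} if the geodesics with initial velocity $\underline L$ have affine length in $\cM$ bounded uniformly over $C$.

\subsection{An ansatz for the singlet}

Put $\rho=|x|$ and consider metrics of the form
\begin{equation}\label{metric}
g=\Omega^2(-dt^2+d\rho^2)+r^2g_{S^2},\qquad r=\rho\phi,\quad \Omega=e^\sigma\phi,
\end{equation}
where $\phi$ and $\sigma$ depend on $(t,\rho)$. We use the orthonormal frame $e_0=\Omega^{-1}\pa_t$, $e_k=\phi^{-1}\big(\pa_k+(e^{-\sigma}-1)\rho^{-1}x_k\pa_\rho\big)$. With $\alpha_\rho=\rho^{-1}\sum x_k\alpha_k$, our version of \eqref{E} is
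\begin{equation}\label{ansatz}
\psi_a=\phi^{-3/2}e^{-\sigma/2}\Psi_a,\qquad \Psi_a=\sum_\pm\big(V_\pm(t,\rho)+W_\pm(t,\rho)\,\alpha_\rho\big)\xi_a^\pm .
\end{equation}
The singlet of \cite{FSY} has a definite parity and corresponds to $V_-=W_-=0$. That is enough for $m=0$. For $m>0$ we use both parities. We regard $V=(V_+,V_-)$ and $W=(W_+,W_-)$ as $\C^2$-valued and set
\[
\{z,z'\}=\im(z^*z'),\qquad \M=-im\operatorname{diag}(1,-1).
\]
The form $\{\cdot,\cdot\}$ is antisymmetric, and
\begin{equation}\label{sym}
\{\M z,z'\}=\{\M z',z\}.
\end{equation}

We call $(\phi,\sigma,V,W)$ \emph{regular} if these functions are smooth, $\phi,\sigma,V$ are even in $\rho$, $W$ is odd in $\rho$, and $\sigma(t,0)=0$. In this case the $\Psi_a$ and the metric
\[
\hat g=\phi^{-2}g=-e^{2\sigma}dt^2+|dx|^2+\frac{e^{2\sigma}-1}{\rho^2}(x\cdot dx)^2
\]
are smooth in $(t,x)$.

For the warped product \eqref{metric}, the Dirac equation takes the standard form
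\[
\pa_t\Psi+\alpha_\rho\Big(\pa_\rho+\frac1\rho\Big)\Psi+\frac\Omega r\,K\Psi=-im\Omega\gamma^0\Psi ,
\]
where $K=\rho\sum\alpha_k\pa_k-\alpha_\rho(\rho\pa_\rho+1)$ is the angular part of the flat operator. For a constant spinor $\xi$ we have $K\xi=-\alpha_\rho\xi$ and $K(\alpha_\rho\xi)=\xi$. Hence the ansatz is preserved, and the Dirac equation becomes
\begin{equation}\label{D}
\left\{
\begin{aligned}
V_t+W_\rho+\frac{1+e^\sigma}\rho W&=e^\sigma\phi\,\M V,\\
W_t+V_\rho+\frac{1-e^\sigma}\rho V&=-e^\sigma\phi\,\M W.
\end{aligned}\right.
\end{equation}

\section{Set up of the problems}\label{sec:setup}

\subsection{The equations in double null coordinates}

Let $u=t-\rho$, $v=t+\rho$, $A=\rho(V+W)$ and $B=\rho(V-W)$. Then \eqref{D} is equivalent to
\begin{equation}\label{N1}
A_v=kB,\qquad B_u=-\bar kA,\qquad\text{where } k=\frac\Omega2\Big(\frac1r+\M\Big),\quad \bar k=\frac\Omega2\Big(\frac1r-\M\Big).
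\end{equation}
By \eqref{sym} we have $\{z,kz'\}=\{\bar kz,z'\}$. Therefore
\[
\cT:=-\{A,A_v\}=-\{B,B_u\}=\frac\Omega2\Big(\{\M A,B\}-\frac1r\{A,B\}\Big).
\]

A rotation acts on the pair $(\psi_1,\psi_2)$ by a unitary matrix, so $T$ is spherically symmetric. To compute it, note that $\overline\psi\gamma_u=-\frac\Omega2\psi^*(1+\alpha_\rho)$ and $\overline\psi\gamma_v=-\frac\Omega2\psi^*(1-\alpha_\rho)$. For two pairs of the form \eqref{ansatz} we have $\sum_a\Psi_a^*(1\pm\alpha_\rho)\Psi_a'=2(V\pm W)^*(V'\pm W')$. The connection terms in $\nabla_u$ and $\nabla_v$ are real multiples of $\alpha_\rho$ and do not affect imaginary parts. We obtain
\[
r^2T_{uu}=-\{A,A_u\},\qquad r^2T_{vv}=-\{B,B_v\},\qquad r^2T_{uv}=\cT,\qquad
\tr_gT=-\frac{2\{\M A,B\}}{r^2\Omega}.
\]
The curvature of \eqref{metric} is given by
\begin{gather*}
G_{uu}=-\frac2r\Big(r_{uu}-\frac{2\Omega_u}\Omega r_u\Big),\qquad
G_{uv}=\frac1{r^2}\Big((r^2)_{uv}+\frac{\Omega^2}2\Big),\\
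\frac{\Omega^2}8R=(\log\Omega)_{uv}+\frac{2r_{uv}}r+\frac{r_ur_v}{r^2}+\frac{\Omega^2}{4r^2},
\end{gather*}
and similarly for $G_{vv}$. The $uv$ component and the trace of the Einstein equations are thus equivalent to the wave equations
\begin{equation}\label{N2}
(r^2)_{uv}=-\frac{\Omega^2}2+2\cT,\qquad
\big(\log(r\Omega^2)\big)_{uv}=\frac1{r^2}\Big(\frac{\Omega^2}4+\Omega\{\M A,B\}-3\cT\Big).
\end{equation}
The remaining components are the constraints $\cC=\cC'=0$, where
\[
\cC=r\Big(r_{uu}-\frac{2\Omega_u}\Omega r_u\Big)-\{A,A_u\},\qquad
\cC'=r\Big(r_{vv}-\frac{2\Omega_v}\Omega r_v\Big)-\{B,B_v\}.
\]
The right-hand sides of \eqref{N1} and \eqref{N2} contain no derivatives. So the Cauchy and characteristic problems are locally solvable by Picard iteration, and a solution extends smoothly as long as $r^{\pm1},\Omega^{\pm1},A,B$ stay bounded.

We shall need the Bianchi identity for a more general mass term, so we verify it directly.

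\begin{Lem}\label{lem:bianchi}
Let $\M$ be any real-linear map of $\C^2$ satisfying \eqref{sym}. Then \eqref{N1} and \eqref{N2} imply $\pa_v\cC=\pa_u\cC'=0$. The same implication holds for the equations linearized at a solution.
\end{Lem}
\begin{proof}
We differentiate $\cT=-\{A,kB\}$. Since $\{A,k\bar kA\}=\{\bar kA,\bar kA\}=0$, we get $\cT_u=-\{A_u,A_v\}-\{A,k_uB\}$. Hence
\[
\pa_v\{A,A_u\}=-\cT_u-2\{A_u,A_v\}=\cT_u-\frac{2\Omega_u}\Omega\cT-\frac{\Omega r_u}{r^2}\{A,B\}.
\]
On the other hand, the first equation of \eqref{N2} gives
\[
\pa_v\Big(rr_{uu}-\frac{2\Omega_u}\Omega rr_u\Big)=\cT_u-\frac{2\Omega_u}\Omega\cT-2r_u\big(r_{uv}+r(\log\Omega)_{uv}\big),
\]
and the two equations together give $r_{uv}+r(\log\Omega)_{uv}=\Omega\{A,B\}/(2r^2)$. Thus $\pa_v\cC=0$. The other identity follows from the symmetry $(u,v,A,B,\M)\mapsto(v,u,B,-A,-\M)$. The computation uses only algebra and the rules of differentiation. It therefore applies to solutions with values in $\R[s]/(s^2)$, which proves the last statement.
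\end{proof}

\subsection{The equations near the center}

Write $\Box=\pa_t^2-\pa_\rho^2$ and $S=\{\M V,V\}-\{\M W,W\}$, so that $\{\M A,B\}=\rho^2S$. We substitute $r=\rho\phi$ and $\Omega=e^\sigma\phi$ into the trace equation and the $uv$ equation. This shows that \eqref{N2} is equivalent to
\begin{align}
3\Big(\Box-\frac2\rho\pa_\rho\Big)\phi+\phi\Big(\Box\sigma+\frac{e^{2\sigma}-1}{\rho^2}\Big)&=2e^\sigma S,\label{T}\\
\frac12\Big(\Box-\frac4\rho\pa_\rho\Big)(\phi^2)+\phi^2\,\frac{e^{2\sigma}-1}{\rho^2}&=2e^\sigma\Big(\phi S+\frac2\rho\{V,W\}\Big).\label{W}
\end{align}
We call \eqref{D}, \eqref{T}, \eqref{W} the \emph{reduced system}. For regular functions all its terms are smooth, even at the zeros of $\phi$. With $P=V+W$ we also have
\begin{equation}\label{C}
\cC=\rho^2\big(\phi\phi_{uu}-2\phi_u^2-2\phi\phi_u\sigma_u-\{P,P_u\}\big)+\rho\phi^2\sigma_u ,
\end{equation}
and similarly for $\cC'$. So both constraints vanish on the axis $\rho=0$.

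Let $d=|t|+\rho$ and $\Delta_\vr=\{d\leq\vr\}$. Every radial null line in $\Delta_\vr$ meets the axis. By Lemma \ref{lem:bianchi}, a regular solution of the reduced system on $\Delta_\vr$ with $\phi>0$ away from the origin gives a solution of \eqref{ED} on $\Delta_\vr\setminus\{0\}$. Its scalar curvature is
\begin{equation}\label{R}
R=-2\tr_gT=4e^{-\sigma}\phi^{-3}S.
\end{equation}

\section{Analysis of the equations}\label{sec:analysis}

\subsection{The massless case: Explicit solutions}

\begin{proof}[Proof of Theorem \ref{thm:massless}]
Put $\mathsf p=\gamma^\mu\pa_\mu\phi$ and $\mathsf x=x^\nu\gamma_\nu$. Then $\phi^{3/2}\psi_a=N\xi_a^+$, where
\[
N=\tfrac12\mathsf p+iE,\qquad E=\tfrac12\mathsf p\mathsf x-\phi .
\]
The wave equation gives $\gamma^\mu\pa_\mu\mathsf p=0$, and the Clifford relations give $\gamma^\mu\mathsf p\gamma_\mu=2\mathsf p$. Hence $\gamma^\mu\pa_\mu N=0$, which proves the Dirac equation.

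The Dirac adjoint of $N$ is $\overline N=\frac12\mathsf p-i\widetilde E$ with $\widetilde E=\frac12\mathsf x\mathsf p-\phi$. For any matrix $X$ we have $\sum_a\overline{\xi_a^+}X\xi_a^+=\frac12\tr\big(X(1+\gamma^0)\big)$. Traces of products of $\gamma$ matrices are real, and they vanish for an odd number of factors. It follows that $\phi^2T_{\mu\nu}$ is the symmetric part of
\[
\frac12\im\tr\big(\overline N\gamma_\mu\,\pa_\nu N\,(1+\gamma^0)\big)
=\frac14\tr\big(\mathsf p\gamma_\mu\,\pa_\nu E-\widetilde E\gamma_\mu\,\pa_\nu\mathsf p\big).
\]
The two terms containing $\mathsf x$ cancel by cyclicity of the trace. What remains is
\[
\frac14\tr\Big(\frac12\mathsf p\gamma_\mu\mathsf p\gamma_\nu-(\pa_\nu\phi)\,\mathsf p\gamma_\mu+\phi\,\gamma_\mu\pa_\nu\mathsf p\Big)
=2\pa_\mu\phi\,\pa_\nu\phi-\phi\,\pa_\mu\pa_\nu\phi-\frac12\eta_{\mu\nu}\,\pa^\lambda\phi\,\pa_\lambda\phi .
\]
Comparison with \eqref{confG} gives $G=2T$.
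\end{proof}

If $\phi$ is radial, then \eqref{explicit} has the form \eqref{ansatz} with $\sigma=0$, $V_-=W_-=0$ and
\[
V_++W_+=(1-iu)\phi_u-i\phi,\qquad V_+-W_+=(1-iv)\phi_v-i\phi .
\]
Take $\phi=\lambda(t^2+\rho^2/3)$ with $\lambda>0$. On the axis, the proper time to the origin is $\tau=\lambda|t|^3/3$. There $G$ is diagonal in our frame, and \eqref{confG} gives $G(e_0,e_0)=8\lambda^{-2}t^{-6}$. Since $R=0$, we conclude that
\begin{equation}\label{blow0}
\Ric_{\mu\nu}\Ric^{\mu\nu}\geq\Big(\frac8{9\tau^2}\Big)^2\quad\text{on the axis}.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:points}]
Choose a smooth function $f$ with $f(s)=s^3$ near $0$, $f(s)=s$ for $|s|\geq1$, and $f'(s)>0$ for $s\neq0$. Then
\[
\phi_1(t,x)=\frac{f(t+\rho)-f(t-\rho)}{2\rho}=\frac12\int_{-1}^1f'(t+s\rho)\,ds
\]
is a smooth solution of the wave equation. It is positive except at the origin, near which it equals $3t^2+\rho^2$. Moreover $\phi_1-1$ is supported in $\{||t|-\rho|\leq1\}$ and is bounded by $C/(1+\rho)$. Set
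\[
\phi(t,x)=1+\sum_{y\in\Sigma}\Big(\phi_1\Big(\frac t\vr,\frac{x-y}\vr\Big)-1\Big).
\]
If the terms belonging to $y\neq y'$ are both nonzero at $(t,x)$, then $|x-y|$ and $|x-y'|$ differ by at most $2\vr$. So both are at least $|y-y'|/2-\vr$. At every point, therefore, either at most one term is nonzero or all terms are $O(\vr)$. For small $\vr$ it follows that $\phi$ is bounded, is positive off $\{0\}\times\Sigma$, and equals $\vr^{-2}(3t^2+|x-y|^2)$ near $(0,y)$. Theorem \ref{thm:massless} and \eqref{blow0} give the solution and the blow-up. For $u\ll-1$ we have $g=\eta$ and $\psi_a=-i\xi_a^+$.

The causal structure is that of Minkowski space, so $\cM=\{t\geq-1\}\setminus J^+(\{0\}\times\Sigma)$ is a future development. A future-inextendible timelike curve in $\cM$ either has $t\to\infty$ or converges to a point of some $J^+(0,y)$. In the second case its past contains all points $(t,y)$ with $-1\leq t<0$. By Lemma \ref{lem:maximal}, $\cM$ is maximal. Finally, $\phi^2du$ is an affine line element on the ingoing radial null lines, and $u$ is bounded above on $\cM$. Hence future null infinity is incomplete.
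\end{proof}

\subsection{The massive case: Expansion at the singular point}

Let $m>0$ and $b>1/3$. Put
\[
\mu=3(1-3b)<0,\qquad \kappa=\sqrt{-\mu/m},
\]
and introduce real coordinates $z_0,\dots,z_3$ on $\C^2$ by
\[
z_+=z_1+iz_2,\qquad z_-=\kappa z_0+i\kappa^{-1}z_3 .
\]
In these coordinates
\begin{align*}
\{z,z'\}&=z_0z_3'-z_3z_0'+z_1z_2'-z_2z_1',\\
\M(z_0,z_1,z_2,z_3)&=(-m\kappa^{-2}z_3,\ mz_2,\ -mz_1,\ -\mu z_0).
\end{align*}
Write $F_j=(V_j,W_j)$ for $j=0,\dots,3$.

Let $\mathcal P_k$ be the space of real homogeneous polynomials of degree $k$ in $(t,\rho)$ that are even in $\rho$. Let $\mathcal E_k$ be the space of pairs of real homogeneous polynomials of degree $k$ whose first entry is even in $\rho$ and whose second entry is odd. Then $\dim\mathcal E_k=k+1$, and $\dim\mathcal P_k=k/2+1$ for even $k$. We look for a formal solution as a sum of terms of \emph{order} $n=0,2,4,\dots$, where the term of order $n$ of $(\phi,\sigma,F_0,\dots,F_3)$ lies in
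\[
\mathcal X_n=\mathcal P_{n+2}\times\rho^2\mathcal P_{n-2}\times\prod_{j=0}^3\mathcal E_{n+j}\qquad(\mathcal P_{-2}=0).
\]
The residuals of \eqref{T}, \eqref{W} and \eqref{D} then split into terms of even order $n\geq0$, lying in
\[
\mathcal Y_n=\mathcal P_n\times\mathcal P_{n+2}\times\prod_{j=0}^3\mathcal E_{n+j-1}.
\]
The four entries of $\M$ first contribute at the orders $6,4,2$ and $0$, respectively. Hence the equation of order $0$ is the reduced system with $\M$ replaced by
\[
\M_0z=(0,0,0,-\mu z_0),\qquad\text{so that } S=\mu(V_0^2-W_0^2).
\]
We call this the \emph{model system}. It makes sense for every real $b$, and $\M_0$ satisfies \eqref{sym}.

\begin{Lem}\label{lem:model}
For every $b\in\R$ the model system has the solution $\phi=t^2+b\rho^2$, $\sigma=0$,
\begin{align*}
F_0&=(1,0), & F_2&=-\frac{b(1+b)}2\,\big(3t^2+\rho^2,\ -2t\rho\big),\\
F_1&=(3t,-\rho), & F_3&=-\frac\mu6\,\big((2+b)t^3+bt\rho^2,\ b\rho(\rho^2-t^2)\big).
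\end{align*}
\end{Lem}
\begin{proof}
Let $\cD(V,W)=(V_t+W_\rho+2W/\rho,\ W_t+V_\rho)$ be the flat Dirac operator. Then $\cD F_0=\cD F_1=\cD F_2=0$ and $\cD F_3=(-\mu\phi,0)$, which is \eqref{D}. Equation \eqref{T} reads $3(2-6b)=2\mu$. Finally,
\[
\frac4\rho\{V,W\}=8bt^2-4b(1-b)\rho^2,
\]
so both sides of \eqref{W} are equal to $(6-10b)t^2+(2b-14b^2)\rho^2$.
\end{proof}

We take this solution as the term of order $0$. For $n\geq2$, the equation of order $n$ for the term $Z_n\in\mathcal X_n$ has the form
\begin{equation}\label{recursion}
L_n(b)Z_n=Y_n .
\end{equation}
Here $Y_n\in\mathcal Y_n$ is determined by the terms of lower order, and $L_n(b)$ is the linearization of the model system at the solution of Lemma \ref{lem:model}. In the monomial bases, the entries of $L_n(b)$ are polynomials in $b$ with rational coefficients.

\begin{Lem}\label{lem:onto}
If $b$ is transcendental, then $L_n(b):\mathcal X_n\to\mathcal Y_n$ is onto for every even $n\geq2$.
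\end{Lem}
\begin{proof}
It suffices to show that $L_n(0)$ is onto, because some maximal minor of $L_n(b)$ is then a nonzero element of $\mathbb Q[b]$. Since $\dim\mathcal X_n-\dim\mathcal Y_n=3$, we have to prove that $\dim\ker L_n(0)\leq3$.

At $b=0$ we have $\mu=3$, $\phi=t^2$, $F_2=0$ and $F_3=(-t^3,0)$. An element $(\dot\phi,\dot\sigma,\dot F_j)$ of the kernel satisfies
\begin{equation}\label{LD}
\begin{gathered}
\cD\dot F_0=\Big(0,\frac{\dot\sigma}\rho\Big),\qquad
\cD\dot F_1=\Big(\dot\sigma,\frac{3t\dot\sigma}\rho\Big),\qquad
\cD\dot F_2=0,\\
\cD\dot F_3=\Big(-3(\dot\phi+t^2\dot\sigma+t^2\dot V_0),\ 3t^2\dot W_0-\frac{t^3\dot\sigma}\rho\Big),
\end{gathered}
\end{equation}
together with
\begin{align}
3\Big(\Box-\frac2\rho\pa_\rho\Big)\dot\phi+t^2\Big(\Box+\frac2{\rho^2}\Big)\dot\sigma&=6(\dot\sigma+2\dot V_0),\label{LT}\\
\Big(\Box-\frac4\rho\pa_\rho\Big)(t^2\dot\phi)+\frac{2t^4}{\rho^2}\dot\sigma&=6\dot\phi+6t^2(\dot\sigma+2\dot V_0)\notag\\
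&\quad+\frac4\rho\big(\dot W_3+t^3\dot W_0+3t\dot W_2+\rho\dot V_2\big).\label{LW}
\end{align}
Each of $\dot\sigma,\dot V_0,\dot W_1$ restricts to a monomial on $t=0$. We impose the three linear conditions that these monomials vanish, and we show that the kernel element is then zero.

\medskip\noindent\emph{Step 1. The lowest powers of $t$.}
By parity we may write
\begin{gather*}
\dot\phi=p\rho^{n+2}+p_2t^2\rho^n+O(t^4),\\
\dot V_3=q_1t\rho^{n+2}+O(t^3),\qquad \dot W_3=q\rho^{n+3}+q_2t^2\rho^{n+1}+O(t^4).
\end{gather*}
From \eqref{LD} we get $q_1=-(n+5)q-3p$ and $2q_2=-(n+2)q_1$, and for some constant $c$,
\[
\dot V_2=c\rho^{n+2}+\frac c2(n+2)(n+3)t^2\rho^n+O(t^4),\qquad \dot W_2=-c(n+2)t\rho^{n+1}+O(t^3).
\]
At $t=0$, equation \eqref{LT} gives $2p_2=(n+2)(n+3)p$, and \eqref{LW} gives
\begin{equation}\label{R1}
p+q+c=0 .
\end{equation}
The coefficient of $t^2$ in \eqref{LW} gives
\[
6p_2-(n+2)(n+5)p=4q_2+2(n+2)(n-3)c .
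\]
After inserting $p_2$ and $q_2$ and dividing by $2(n+2)$, this becomes
\begin{equation}\label{R2}
(n-1)p=(n+5)q+(n-3)c .
\end{equation}

A third relation comes from the constraint. The linearization $\dot\cC$ of \eqref{C} is a polynomial which vanishes at $\rho=0$. By Lemma \ref{lem:bianchi} applied to $\M_0$, we have $\pa_v\dot\cC=0$ where $t\neq0$ and $\rho>0$. Hence $\dot\cC\equiv0$. At $t=0$ this says
\[
\frac12\dot\phi=\pa_u\dot P_3-\rho\,\pa_u\dot P_2-2\dot P_2 ,\qquad \dot P_j=\dot V_j+\dot W_j .
\]
Since $\pa_u=\frac12(\pa_t-\pa_\rho)$, we obtain $\frac12p=\frac12\big(q_1-(n+3)q\big)+nc$, that is,
\begin{equation}\label{R3}
2p+(n+4)q=nc .
\end{equation}

Equations \eqref{R1} and \eqref{R3} give $q=c$ and $p=-2c$. Then \eqref{R2} gives $4nc=0$. So $p=p_2=q=c=0$. Together with parity and our three conditions, this shows that every $\dot F_j$ vanishes at $t=0$. Moreover $\dot\sigma=O(t^2)$ and $\dot\phi=O(t^4)$.

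\medskip\noindent\emph{Step 2. The higher powers of $t$.}
The operator $\cD-\pa_t$ acts only in $\rho$. So if $F$ vanishes at $t=0$ and $\cD F=O(t^l)$, then $F=O(t^{l+1})$. In particular $\dot F_2=0$. Suppose that for some even $l\geq2$,
\[
\dot\phi=\lambda(\rho)\,t^{l+2}+O(t^{l+4}),\qquad \dot\sigma=\nu(\rho)\,t^l+O(t^{l+2}).
\]
By \eqref{LD}, $\dot F_0=O(t^{l+1})$ and $\dot F_3=O(t^{l+3})$. The lowest powers of $t$ in \eqref{LT} and \eqref{LW} now give
\[
(l+2)\big(3(l+1)\lambda+(l-3)\nu\big)=0,\qquad (l+1)(l+6)\lambda=6\nu .
\]
Hence $l(l+1)(l+3)\lambda=0$, and so $\lambda=\nu=0$. By induction $\dot\phi=\dot\sigma=0$, and then \eqref{LD} gives $\dot F_j=0$ for all $j$.
\end{proof}

From now on $b>1/3$ is transcendental. Solving \eqref{recursion} successively, we obtain a formal power series solution of the reduced system. We call a function \emph{flat} on a set if it vanishes there with all its derivatives.

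\begin{Lem}\label{lem:axis}
Near the origin there are regular functions $(\phi^\circ,\sigma^\circ,V^\circ,W^\circ)$ which have this Taylor series at the origin and for which the residuals of the reduced system are flat on the axis.
\end{Lem}
\begin{proof}
Borel's lemma gives regular functions with the required Taylor series. Their residuals are flat at the origin. Let $k\geq2$ be even. Suppose that the residual of the second equation in \eqref{D}, which is odd in $\rho$, is $O(\rho^{k-1})$, and that the other residuals, which are even, are $O(\rho^{k-2})$. This is true for $k=2$. We make three corrections in turn.

First, adding $h(t)\rho^{k-1}$ to $W$ changes the residual of the first equation in \eqref{D} by $(k+1)h\rho^{k-2}+O(\rho^k)$. We choose $h$ to remove the coefficient of $\rho^{k-2}$ in that equation.

Second, let $\phi_0(t)=\phi(t,0)$, and add $\phi_0h_1(t)\rho^k$ to $\phi$ and $h_2(t)\rho^k$ to $\sigma$. The coefficients of $\rho^{k-2}$ in \eqref{T} and \eqref{W} change by
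\[
-(k+1)\phi_0\big(3kh_1+(k-2)h_2\big)\qquad\text{and}\qquad \phi_0^2\big(2h_2-k(k+3)h_1\big).
\]
Since $6k+k(k+3)(k-2)=k^2(k+1)\neq0$, both coefficients can be removed. The division by $\phi_0=t^2+O(t^4)$ is harmless because they are flat at $t=0$.

Third, adding $h_3(t)\rho^k$ to $V$ changes the residual of the second equation in \eqref{D} by $kh_3\rho^{k-1}+O(\rho^{k+1})$. We choose $h_3$ to remove the coefficient of $\rho^{k-1}$.

Each correction keeps the assumed orders of vanishing, and changes the residuals already improved only by $O(\rho^k)$. All the functions $h,h_1,h_2,h_3$ are flat at $t=0$. So the hypothesis now holds for $k+2$, and the Taylor series at the origin is unchanged. We sum the corrections by Borel's lemma in $\rho$, with $t$ as a parameter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:massive}]
We correct the functions of Lemma \ref{lem:axis} by integrating \eqref{N1} and \eqref{N2} sideways from the axis. For small $\vr$ we have on $\Delta_\vr$
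\begin{equation}\label{sizes}
r^\circ\asymp\rho d^2,\qquad \Omega^\circ\asymp d^2,\qquad |A_j^\circ|+|B_j^\circ|\leq C\rho d^j .
\end{equation}
Let $Z=(Z^r,Z^\Omega,Z^A,Z^B)$ be the difference between $(r^2,\log(r\Omega^2),A,B)$ and its approximate value. Set
\[
|Z|_*=\frac{|Z^r|}{\rho^2d^4}+|Z^\Omega|+\sum_{j=0}^3\frac{|Z^A_j|+|Z^B_j|}{\rho d^j},\qquad
\|Z\|_N=\sup_{\Delta_\vr\cap\{\rho>0\}}\rho^{-N}|Z|_* .
\]
The equations take the form $(Z^r_{uv},Z^\Omega_{uv},Z^A_v,Z^B_u)=\mathcal N(t,\rho,Z)$. Since $\phi^\circ\geq c\rho^2$, Lemma \ref{lem:axis} shows that $\mathcal N(\cdot,0)$ and all its derivatives are $O(\rho^N)$ for every $N$.

The bounds \eqref{sizes} persist on the set $|Z|_*\leq1/2$. There $\Omega/r=O(\rho^{-1})$, $\{A,B\}=O(\rho^2d^3)$, $\{\M A,B\}=O(\rho^2)$, and $\Omega\,\M A$ and $\Omega\,\M B$ are $O(d^3)$. The Lipschitz constants of these expressions with respect to $|\cdot|_*$ obey the same bounds. Hence the components $\mathcal N^r$, $\mathcal N^\Omega$, $\mathcal N^A_j$, $\mathcal N^B_j$ have Lipschitz constants
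\begin{equation}\label{lip}
Cd^4,\qquad C\rho^{-2},\qquad Cd^j,\qquad Cd^j .
\end{equation}

The operators
\[
I_+h(t,\rho)=2\int_0^\rho h(t-\rho+s,s)\,ds,\qquad I_-h(t,\rho)=-2\int_0^\rho h(t+\rho-s,s)\,ds
\]
are right inverses of $\pa_v$ and $\pa_u$, and they commute with $\pa_t$. On their paths of integration $d$ does not exceed $d(t,\rho)$. Let $\mathcal I=(I_+I_-,\,I_+I_-,\,I_+,\,I_-)$. Integrating the powers of $\rho$ and using \eqref{lip}, we find
\[
\|\mathcal I\mathcal N(Z)-\mathcal I\mathcal N(Z')\|_N\leq\frac{C_0}N\|Z-Z'\|_N\qquad\text{if } |Z|_*,|Z'|_*\leq\frac12,\quad N\geq2,
\]
with $C_0$ independent of $N$ and $\vr$. Fix $N_0\geq\max(2,2C_0)$, and take $\vr$ so small that $\vr^{N_0}\|\mathcal I\mathcal N(0)\|_{N_0}\leq1/4$. The iterates $Z_0=0$, $Z_{i+1}=\mathcal I\mathcal N(Z_i)$ then satisfy $|Z_i|_*\leq1/2$. They converge to a fixed point $Z$ in every norm $\|\cdot\|_N$ with $N\geq N_0$.

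We claim that $\sup_i\|\pa_t^lZ_i\|_N<\infty$ for all $l$ and all $N\geq N_0$. Assume this for fewer than $l$ derivatives. All derivatives of $\mathcal N$ are bounded by negative powers of $\rho$. Therefore $\pa_t^l[\mathcal N(Z_i)]$ is the sum of $\pa_Z\mathcal N(Z_i)\,\pa_t^lZ_i$ and of terms that are $O(\rho^N)$ for every $N$, uniformly in $i$. This gives
\[
\|\pa_t^lZ_{i+1}\|_N\leq\tfrac12\|\pa_t^lZ_i\|_N+C_{l,N},
\]
and the claim follows. The identities $\pa_\rho I_\pm h=\mp I_\pm\pa_th\pm2h$ give the same bounds for all mixed derivatives. So $Z$ is smooth and flat on the axis.

Since $\phi^\circ\geq c\rho^2$, the resulting $\phi,\sigma,V,W$ differ from the approximate ones by functions that are flat on the axis. They form a regular solution of the reduced system on $\Delta_\vr$ with the prescribed Taylor series. In particular $\phi=t^2+b\rho^2+O(d^4)$ and $S(0)=\mu$. The theorem follows from Section \ref{sec:setup} and \eqref{R}, with $\hat\psi_a=e^{-\sigma/2}\Psi_a$.
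\end{proof}

\subsection{The exterior region: Truncation of the spinors}

It remains to join the local solution to a Schwarzschild end without hiding the singularity. The spinors can be cut off arbitrarily sharply, because
\begin{equation}\label{cutoff}
\{\chi A,\pa_\rho(\chi A)\}=\chi^2\{A,\pa_\rho A\}\qquad\text{for real }\chi .
\end{equation}
We cut them off just outside the future light cone of the singular point. Only a thin strip along this cone then has to be controlled.

\begin{Lem}\label{lem:strip}
Let $\Lambda\geq1$ and $-2\delta\leq u_0<0$. Consider smooth characteristic data for \eqref{N1}, \eqref{N2} such that, for some $r_0,r_1,\Omega_0\in[\Lambda^{-1},\Lambda]$,
\begin{itemize}
\item on $\{u_0\}\times[v_0,\infty)$ we have $A=B=0$, $\Omega=\Omega_0$ and $r=r_0+r_1(v-v_0)$;
\item on $[u_0,0]\times\{v_0\}$ we have $|A|\leq\Lambda$ and $|r-r_0|+|\Omega-\Omega_0|\leq\Lambda\delta$.
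\end{itemize}
If $\delta$ is small in terms of $\Lambda$ and $m$, then the solution is smooth on $[u_0,0]\times[v_0,\infty)$, and there $\Omega\leq2\Omega_0$ and $r_v>0$.
\end{Lem}
\begin{proof}
Suppose that $\Omega/\Omega_0$ and $r(u,v)/r(u_0,v)$ lie in $[1/2,2]$ on a rectangle with past corner $(u_0,v_0)$. All constants below depend only on $\Lambda$ and $m$. Since $\bar k$ is the Hermitian adjoint of $k$, \eqref{N1} gives the conservation law $\pa_v|A|^2+\pa_u|B|^2=0$. Hence $\int|A|^2du\leq C\delta$ on every line $v=\text{const}$. It follows that
\[
\int|A|\,du\leq C\delta,\qquad |B|\leq C\delta,\qquad \int|A||B|\,du\leq C\delta^2 .
\]
Integrating \eqref{N2} in $u$, we obtain
\begin{align*}
\big|(r^2)_v(u,v)-(r^2)_v(u_0,v)\big|&\leq C\delta,\\
\big|(\log(r\Omega^2))_v(u,v)-(\log(r\Omega^2))_v(u_0,v)\big|&\leq C\delta\,(1+v-v_0)^{-2}.
\end{align*}
For small $\delta$ the first inequality gives $r_v>0$. Integrating both in $v$ shows that $r(u,v)/r(u_0,v)$ and $\Omega/\Omega_0$ are $1+O(\delta)$, which improves our assumption. By \eqref{N1}, $A$ is bounded on bounded sets. So the solution extends to the whole strip.
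\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $m>0$ we start from the solution of Theorem \ref{thm:massive} with a transcendental $b\in(1/3,1/2)$. For $m=0$ we put $b=1/3$ and start from \eqref{explicit} with $\phi=t^2+\rho^2/3$. In both cases
\begin{equation}\label{expansions}
2r_v=v^2+(3b-1)\rho^2+O(d^4),\qquad -2r_u=u^2+(3b-1)\rho^2+O(d^4),
\end{equation}
and the error terms are absent when $m=0$. On the cone $u=0$, the Hawking mass $M$ satisfies
\[
\frac{2M}r=1+\frac{4r_ur_v}{\Omega^2}=\frac{4(1-2b)}{1+b}+O(d^2).
\]
Fix $\vr$ so small that this is positive in $\Delta_\vr$ and that, if $m>0$, we have $r_u<0<r_v$ on $\Delta_\vr\setminus\{0\}$. Put $t_1=\vr/4$. For a small $\delta>0$ let
\[
\rho_1=t_1+\delta,\qquad \rho_2=\rho_1+\delta^3,\qquad u_0=t_1-\rho_2,\qquad v_0=t_1+\rho_2 .
\]
All constants below are independent of $\delta$.

\medskip\noindent\emph{Step 1. The data.}
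On the line $t=t_1$ we keep $\Omega$ and $\Omega_t$ and replace $A,B$ by $\chi A,\chi B$. Here $\chi$ is smooth with values in $[0,1]$, equals $1$ on a neighborhood of $\rho\leq\rho_1$, and equals $0$ on a neighborhood of $\rho\geq\rho_2$. Along this line,
\[
\pa_\rho r=r_v-r_u,\qquad \pa_\rho r_u=r_{uv}-r_{uu},\qquad \pa_\rho r_v=r_{vv}-r_{uv}.
\]
We express $r_{uv}$ by \eqref{N2} and $r_{uu},r_{vv}$ by the constraints, using
\[
\{A,A_u\}=-\cT-\{A,\pa_\rho A\},\qquad \{B,B_v\}=-\cT+\{B,\pa_\rho B\}.
\]
In this way the constraints become an ODE system for $(r,r_u,r_v)$. By \eqref{cutoff}, its right-hand side is bounded independently of $\chi$. We solve it from $\rho_1$ to $\rho_2$, and the unknowns change by $O(\delta^3)$. By \eqref{expansions} we have $r_u\leq-c\delta^2$ and $r_v\geq c$ at $\rho_1$. So for small $\delta$ the data near $\rho_2$ are vacuum data with $r_u<0<r_v$ and $M>0$.

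By Birkhoff's theorem, these vacuum data are induced by a radial spacelike curve in the exterior Schwarzschild region of mass $M$. We continue this curve as a spacelike curve until it joins a static slice. This defines smooth data satisfying the constraints on the half-line $\{t=t_1,\ \rho\geq t_1\}$.

Since $t_1+\delta/2<\rho_1$, there is a smooth function $h$ with $0\leq h'<1$ such that $h=-\delta/2$ near $\rho=0$ and $h=t_1$ for $\rho\geq\rho_1$. Let $\cH=\{t=h(\rho)\}$. It carries the data of the local solution for $\rho\leq\rho_1$ and the data just constructed for $\rho\geq\rho_1$. Then $\cH\cong\R^3$ is spacelike, $u<0$ on $\cH$, and $(1)$ holds.

\medskip\noindent\emph{Step 2. The evolution.}
We claim that the solution exists on
\[
\cM=\{t\geq h(\rho),\ u<0\}.
\]
The part $v\leq t_1+\rho_1$ lies in $\Delta_\vr$, and there we use the local solution. The rest is obtained from the Cauchy problem for \eqref{N1}, \eqref{N2} with data on the above half-line. By uniqueness, the two solutions agree on the overlap. The domain of dependence of the half-line has three parts.

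In the part $u\leq u_0$, the solution is exterior Schwarzschild.

The part $u_0\leq u\leq0$, $v\leq v_0$ is a triangle of size $O(\delta)$. On its base, $r^{\pm1}$, $\Omega^{\pm1}$, $A$, $B$ and the first derivatives of $r$ and $\Omega$ are uniformly bounded. For small $\delta$, Picard iteration gives a smooth solution on the triangle. There $A$ and $B$ are uniformly bounded, and $r,r_v,\Omega$ stay within $O(\delta)$ of their positive values at $(t,\rho)=(t_1,t_1)$.

The last part is the strip $u_0\leq u\leq0$, $v\geq v_0$. Its boundary $u=u_0$ is a complete outgoing Schwarzschild cone. For $v\geq v_0$ we replace $v$ by the affine parameter of this cone that agrees with $v$ to first order at $v_0$. The equations keep their form if $\Omega^2dv$ and $B\,dv^{1/2}$ are kept fixed. On $u=u_0$ the function $\Omega$ is now constant, and $r$ is affine because $\cC'=0$. So Lemma \ref{lem:strip} applies when $\delta$ is small.

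This proves the claim. The constraints hold everywhere by Lemma \ref{lem:bianchi}, so we have a solution of \eqref{ED}. The functions $u$ and $v$ are nondecreasing along future-directed causal curves. Hence the causal past of any point of $\cM$ is contained in a compact subset of $\cM$, and $\cM$ is a future development of $\cH$.

\medskip\noindent\emph{Step 3. The singularity.}
The center is the segment $\{\rho=0,\ -\delta/2\leq t<0\}$, and $\tau\sim|t|^3/3$ on it. For $m=0$, assertion $(2)$ is \eqref{blow0}. For $m>0$, the Ricci tensor at the center is diagonal in our frame by symmetry. So $\Ric_{\mu\nu}\Ric^{\mu\nu}\geq R^2/4$ there, and $(2)$ follows from Theorem \ref{thm:massive}.

Along a future-inextendible timelike curve in $\cM$, either $v\to\infty$ or $u\to0$. In the first case its past meets $\cH$ in an unbounded set. In the second case its past contains the whole center. By Lemma \ref{lem:maximal}, $\cM$ is maximal.

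On the cone $C=\{u=u_0\}$ take $L=\pa_v$ and $\underline L=\Omega^{-2}\pa_u$. The ingoing geodesics from $C$ leave $\cM$ at $u=0$. Their affine length is
\[
\int_{u_0}^0\Omega^2(u,v)\,du\leq8\Omega_0^2\,\delta\qquad\text{for all }v\geq v_0,
\]
which proves $(3)$.

Finally, $r_v>0$ in all three parts of Step 2. In the region covered by the local solution, \eqref{expansions} gives $r_v\geq0$, with strict inequality if $m>0$. This proves $(4)$.
\end{proof}

\begin{Rem}\label{rem:final}
The solutions of Theorem \ref{main} are smooth up to the Cauchy horizon $\{u=0,\ v>0\}$. Near the singular point, the constraint $\cC'=0$ gives
\[
\phi^2T_{vv}=2(t+b\rho)^2-\frac{1+b}2(t^2+b\rho^2)+O(d^4).
\]
So the null energy condition fails along $t=-b\rho$, at spacelike separation from the singularity.

The solutions of Corollary \ref{cor:points} are unstable. Indeed, for $0\leq\lambda<1$ the function $1+\lambda(\phi-1)$ is a positive solution of the wave equation, and \eqref{explicit} turns it into a solution of \eqref{ED} that is regular on all of $\R^{1+3}$. We do not know whether \eqref{ED} has naked singularities that persist under all small perturbations of the data.
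\end{Rem}

\end{document}
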